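# Minimality and second order rectifiability of the blow-up set of stationary harmonic maps

Claude

*Autonomous unpublished manuscript*

## Abstract

A sequence of stationary harmonic maps with bounded energy loses energy along a closed rectifiable set of codimension two. We prove that this set is contained, up to a null set, in countably many $C^{2,\alpha}$ submanifolds, that its mean curvature vanishes almost everywhere, and that the density of the lost energy has zero derivative along it. The target is an arbitrary smooth compact manifold. Nothing is assumed about the weak limit, which may be singular and need not be stationary. The same conclusions hold for the blow-up loci of Yang–Mills connections.

## Introduction

This paper concerns the geometry of the set on which a sequence of stationary harmonic maps fails to converge strongly. Let $M$ be a smooth Riemannian manifold of dimension $n\ge3$, let $N\subset\mathbb R^d$ be a smooth closed manifold, and put $m=n-2$. Let $u_k:M\to N$ be stationary harmonic maps with locally uniformly bounded energy. Lin [L] proved that, along a subsequence, $u_k\rightharpoonup u$ in $H^1_{\rm loc}$ and

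$$|\nabla u_k|^2dv\rightharpoonup\mu=|\nabla u|^2dv+\nu,\qquad \nu=\Theta\,\mathcal H^m\lfloor\Sigma. \tag{0.1}$$

Here $\Theta(x)=\lim_{r\to0}\mu(B_r(x))/(\omega_mr^m)$. The *blow-up set* $\Sigma=\{\Theta>0\}$ is closed and $m$-rectifiable, and $u$ is smooth outside it.

The defect measure $\nu$ has the form of a weighted area, and it arises from critical points. This leads to the following question:

*Is the blow-up set minimal?*

Li and Tian [LT] showed that the first variation of $\nu$ cancels the divergence of the stress-energy tensor of $u$. Thus $\nu$ is a stationary varifold exactly when $u$ is a stationary map. Ding, Li and Li [DLL] showed that this can fail; see also [LW]. In general the first variation of $\nu$ is only known to be the divergence of an $L^1$ tensor. The regularity theory for varifolds [A], [Sc], [Me], [Sa], [O] requires it to be at least a measure, and so does not apply. Nor can $u$ be treated as a harmless background: Jiang, Li and Yu [JLY] recently constructed stationary maps whose bubbles collapse on an arbitrary compact null subset of a line.

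The values of $\Theta$ are now understood through the energy identity of Lin and Rivière [LR] and Naber and Valtorta [NV]. As far as we know, no regularity of $\Sigma$ beyond rectifiability has been proved for general sequences.

Our main result is that both Euler–Lagrange equations for a weighted area hold almost everywhere on $\Sigma$.

**Theorem A.** *Let $\alpha\in(0,1)$. There are countably many $m$-dimensional $C^{2,\alpha}$ submanifolds $S_j\subset M$ and compact sets $Z_j\subset S_j\cap\Sigma$ such that $\mathcal H^m(\Sigma\setminus\bigcup_jZ_j)=0$ and:*

(i) *the mean curvature vector of $S_j$ vanishes at every point of $Z_j$;*

(ii) *$|\Theta(x)-\Theta(y)|\le C_j\operatorname{dist}(x,y)^{1+\alpha}$ for $x,y\in Z_j$.*

**Corollary.** *If $S\subset M$ is any $m$-dimensional $C^2$ submanifold, then its mean curvature vector vanishes $\mathcal H^m$-a.e. on $S\cap\Sigma$.*

For example, no energy can be lost on any subset of a circle in $\mathbb R^3$.

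Theorem A rests on a decay estimate for the whole measure $\mu$, including the energy of $u$. Below, $T_x$ is the approximate tangent plane of $\Sigma$, and we use normal coordinates centered at $x$.

**Theorem B.** *For $\mathcal H^m$-a.e. $x\in\Sigma$ and every $\beta\in(0,1)$,*

$$\int_{B_r}\operatorname{dist}(y,T_x)^2\,d\mu(y)=O(r^{m+2+2\beta})\qquad\text{as }r\to0. \tag{0.2}$$

*In particular, $|\nabla u(y)|=O(|y|^{\beta-1})$ as $y\to0$ in each cone $\{\operatorname{dist}(y,T_x)\ge c|y|\}$, $c>0$.*

Where $\Sigma$ has no holes, the same estimates give full regularity.

**Theorem C.** *Suppose that $\Sigma$ is an $m$-dimensional $C^1$ submanifold near $x_0\in\Sigma$, and that $\Theta|_\Sigma$ is continuous at $x_0$. Then, in a neighborhood of $x_0$, $\Sigma$ is a smooth minimal submanifold, $\Theta$ is constant on $\Sigma$, and $u$ is smooth.*

Since $\Theta$ is upper semicontinuous, the continuity assumption holds at a dense set of points of $\Sigma$.

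Tian [T] extended Lin's theory to Yang–Mills connections, and proved that the blow-up loci of anti-self-dual instantons are calibrated. For general Yang–Mills connections, stationarity can again be lost in weak limits; see [HLW] for an example with singular connections.

**Theorem D.** *Let $A_k$ be smooth Yang–Mills connections, with a fixed compact structure group and locally uniformly bounded energy, on a manifold of dimension $n\ge5$. Suppose $|F_{A_k}|^2dv\rightharpoonup\mu$, and put $m=n-4$. Then Theorem A, its Corollary and (0.2) hold for $\Sigma=\{\Theta>0\}$.*

We describe the proof. We do not separate $\nu$ from $u$. Instead we run the excess decay scheme of De Giorgi and Allard [A] on the limiting stress-energy tensor, viewed as a generalized varifold in the sense of [AS]. The excess is the left side of (0.2).

The linearized problem then has three unknowns:

- a harmonic function $a$ on the plane, which describes the position of $\Sigma$;
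- a harmonic function $v$ off the plane, which describes $u$ and may have a logarithmic singularity;
- a nonnegative remainder, which records the bubbles of $u$ in the holes of $\Sigma$.

The last two can obstruct decay. We remove the remainder with a three ball lemma, in the spirit of Simon's non-concentration estimates [Si]. The lemma is applied only at scales where the tilt is negligible, so that the limit is essentially two-dimensional. A Pohozaev identity then removes the logarithm. The comparison of radial with angular energy in this step is a standard device of neck analysis, and is central in [NV].

Our results have limits. We do not claim that $S_j$ is minimal away from $Z_j$, or that almost every point of $\Sigma$ has a neighborhood as in Theorem C. We also do not settle the codimension three conjecture for analytic targets, which [JLY] leaves open.

Section 1 contains the consequences of stationarity that we need, and Section 2 the three ball lemma. Theorem B is proved in Section 3, and Theorems A and C in Section 4. Section 5 treats Yang–Mills connections.

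## 1. Preliminaries

All statements are local, so we work in a fixed compact part of $M$. After passing to a further subsequence, the tensor-valued measures $\langle du_k,du_k\rangle dv$ converge weakly to a symmetric tensor-valued measure $Q$. We use the following facts from [L, §§1, 2, 5]; the third rests on Bethuel's theorem [B].

**(P1)** $Q\ge0$ and $\operatorname{tr}Q=\mu$. The tensor $T=\mu g-2Q$ satisfies $\int\langle T,\nabla X\rangle=0$ for every compactly supported vector field $X$.

**(P2)** For small $r$, the function $e^{Cr}r^{-m}\mu(B_r(x))$ is nondecreasing. We have $\mu(B_r(x))\le\Lambda r^m$ for all $x$, and $\mu(B_r(x))\ge\theta_0r^m$ for $x\in\Sigma$, where $\theta_0>0$.

**(P3)** There is $\varepsilon_0>0$ with the following property. If $r$ is small and $\mu(B_r(x))\le\varepsilon_0r^m$, then in $B_{r/2}(x)$ the map $u$ is smooth and harmonic, $Q=\langle du,du\rangle dv$, and
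$$r|\nabla u|+r^2|\nabla^2u|\le C\big(r^{-m}\mu(B_r(x))\big)^{1/2}.$$

**(P4)** For $\mathcal H^m$-a.e. $x\in\S$ the rescaled measures $\mu_{x,r}=r^{-m}\mu(x+r\,\cdot)$ converge to $\Theta(x)\mathcal H^m\lfloor T_x$, for an $m$-plane $T_x$. Here and below $\S$ stands for $\Sigma$.

Unless stated otherwise, constants depend only on the fixed part of $M$, on $N$, and on $\Lambda$ and $\theta_0$.

By a *configuration with error $\kappa$* we mean the restriction of $(g,u,Q)$ to a small coordinate ball, dilated to a Euclidean ball of radius at most $4$, such that $\|g-\delta\|_{C^3}\le\kappa\le1/100$. Normal coordinates at scale $r$ give $\kappa\le Cr^2$. Restricting to a smaller ball and dilating again does not increase $\kappa$.

In a configuration, balls are Euclidean, and we write $\mu=\sum_iQ_{ii}$ and $T=\mu I-2Q$. These differ from the intrinsic quantities by $O(\kappa)\mu$. Hence (P1) becomes

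$$\Big|\int T:\nabla X\Big|\le C\kappa\|X\|_{C^1}. \tag{1.1}$$

Write $x=(z,w)\in\mathbb R^m\times\mathbb R^2$, $t=|w|$ and $L=\{w=0\}$. The indices $j,l$ refer to $z$, and $p,q$ to $w$. Define the *tilt measure* $K=\sum_jQ_{jj}$. Then

$$\operatorname{tr}T=m\mu,\qquad\sum_pT_{pp}=2K,\qquad|Q_{jl}|\le K,\qquad|Q(e_j,Y)|\le C|Y|(K\mu)^{1/2}. \tag{1.2}$$

The last expression is understood through densities with respect to $\mu$. Fix a smooth nonincreasing function $\chi=\chi(t)$ with $\chi=1$ for $t\le1$ and $\chi=0$ for $t\ge2$.

**Lemma 1.1.** *For a configuration on $B_R$ and $r<R$,*
$$K(B_r)\le C(r,R)\Big(\int_{B_R}t^2d\mu+\kappa\Big).$$

*Proof.* Take $X=\zeta^2w$, where $\zeta(|x|)$ is a cutoff function in $B_R$ equal to $1$ on $B_r$. Then $T:\nabla X=2\zeta^2K+2\zeta T(\nabla\zeta,w)$. Since $\nabla\zeta$ is a bounded multiple of $(z,w)$,
$$|T(\nabla\zeta,w)|\le Ct^2\mu+Ct(K\mu)^{1/2}.$$
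Now use (1.1) and Young's inequality. ∎

**Lemma 1.2.** *For a configuration on $B_4$ and $f\in C_c^\infty(\{|z|<2\})$,*
$$\Big|\int\chi\,\nabla f(z)\,d\mu\Big|+\Big|\int\chi\,w\,\Delta f(z)\,d\mu\Big|\le C\|f\|_{C^2}\Big(\int_{B_4}t^2d\mu+\kappa\Big).$$

*Proof.* Use (1.1) with $X=\chi fe_j$ and with $X=\chi(fe_p-w_p\nabla f)$. Both fields are supported in $B_3$. Terms containing $\nabla\chi$ are supported where $t\ge1$, so they are bounded by $C\int t^2d\mu$. As $T$ is symmetric, the remaining terms are
$$\chi\big(\partial_jf\,\mu-2Q(e_j,\nabla f)\big)\qquad\text{and}\qquad-\chi w_p\big(\Delta f\,\mu-2Q:\nabla^2f\big).$$
The parts involving $Q$ are bounded by $CK$, and Lemma 1.1 applies. ∎

**Lemma 1.3.** *For a configuration on $B_4$, $x_0\in L\cap B_3$ and $0<s\le1/2$,*
$$s^{-m}\int_{B_s(x_0)}t^2d\mu\le C\int_{B_4}t^2d\mu+C(s)\kappa.$$

*Proof.* Translate $x_0$ to $0$ and put $r=|x|$. Let $\gamma_1$ be smooth and nonincreasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $\rho\in[2s,1]$ put $\gamma(r)=\gamma_1(r/\rho)$ and $\Gamma(r)=\int_r^\infty\sigma\gamma(\sigma)d\sigma$. For $X=t^2\gamma x+2\Gamma w$ the terms in $T(x,w)$ cancel, and
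$$T:\nabla X=t^2(m\gamma+r\gamma')\mu-2t^2r\gamma'Q(\partial_r,\partial_r)+4\Gamma K.$$
The last two terms are nonnegative. Therefore
$$\frac d{d\rho}\Big(\rho^{-m}\int t^2\gamma_1(r/\rho)\,d\mu\Big)\ge-C(s)\kappa.$$
Integrate from $2s$ to $1$. ∎

**Lemma 1.4.** (i) *Consider configurations on $B_R$ with $\int_{B_R}t^2d\mu_i+\kappa_i\to0$. Along a subsequence, for some constant $\theta\ge0$,*
$$\mu_i\rightharpoonup\theta\,\mathcal H^m\lfloor L,\qquad (Q_i)_{pq}\rightharpoonup\tfrac\theta2\delta_{pq}\mathcal H^m\lfloor L.$$

(ii) *There is $\varepsilon_2>0$ such that, if $0\in\Sigma$ and $\int_{B_2}t^2d\mu+\kappa\le\varepsilon_2$, then every affine function $F$ on $\mathbb R^m$ satisfies*
$$\sup_{|z|\le1}|F|^2\le C\int_{B_1}|F(z)|^2d\mu.$$

*Proof.* Any limit of $Q_i$ is supported in $L$, and by Lemma 1.1 it has $Q(e_j,\cdot)=0$. The fields $X=\varphi e_j$ show that the limit $\mu$ is translation invariant along $L$. The fields $X=\varphi w_qe_p$ show that $T_{pq}=0$. This proves (i). If $0\in\Sigma$, then $\theta$ is bounded below by (P2). So (ii) follows from (i) by contradiction, after normalizing $F$. ∎

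## 2. A three ball lemma

We first describe the linearization. Consider configurations on $B_R$ and positive numbers $H_i$ with

$$\int_{B_R}t^2d\mu_i\le H_i\to0,\qquad\kappa_i=o(H_i). \tag{2.1}$$

**Lemma 2.1.** *Along a subsequence, there are constants $c_i\in\mathbb R^d$ such that $H_i^{-1/2}(u_i-c_i)\to v$ in $C^1_{\rm loc}(B_R\setminus L)$, where $v$ is harmonic. Moreover,*

$$H_i^{-1}t^2\mu_i\rightharpoonup t^2|\nabla v|^2dx+\mathfrak h, \tag{2.2}$$

*where $\mathfrak h$ is a nonnegative measure on $L$. We have $\int t^2|\nabla v|^2\le1$, and $\int_{B_r\setminus L}|\nabla_zv|^2<\infty$ for $r<R$.*

*Proof.* On a compact subset of $B_R\setminus L$ the mass of $\mu_i$ is $O(H_i)$. By (P3), $|\nabla u_i|+|\nabla^2u_i|=O(H_i^{1/2})$ there, and the harmonic map equation gives $\Delta_{g_i}u_i=O(H_i)$. The set $B_R\setminus L$ is connected, so we obtain $v$ and (2.2). The last assertion follows from Lemma 1.1. ∎

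For a configuration on $B_1$ put
$$M(s)=s^{-m}\int_{B_s}t^2d\mu .$$
The next lemma says that, when the tilt is negligible, slow decay of $M$ passes from one scale to the next.

**Lemma 2.2.** *There are $\tau\in(0,1/2)$ and $\varepsilon_1>0$ such that, if*
$$M(1)\le\varepsilon_1,\qquad K(B_1)+\kappa\le\varepsilon_1M(1),\qquad M(\tau)\ge\tau M(1),$$
*then $M(\tau^2)\ge\tau M(\tau)$.*

*Proof.* The number $\tau$ will be fixed below. Suppose that the statement fails for a sequence of configurations with $\varepsilon_1\to0$. Then $H_i=M_i(1)>0$, condition (2.1) holds, and $K_i(B_1)=o(H_i)$. Hence the function $v$ of Lemma 2.1 depends only on $w$.

For $X=\varphi t^2e_j$ with $\varphi\in C_c^\infty(B_1)$,
$$T:\nabla X=t^2\partial_j\varphi\,\mu-2t^2Q(e_j,\nabla\varphi)-4\varphi\,Q(e_j,w).$$
By (1.2), the integrals of the last two terms are $O\big((K_i(B_1)H_i)^{1/2}\big)=o(H_i)$. So the limit in (2.2) is invariant under translations along $L$. Thus $\mathfrak h=h\,\mathcal H^m\lfloor L$ with $h$ constant.

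Regard $w$ as a complex variable. The components of $w\,\partial_wv$ are holomorphic in the punctured unit disc, and their $L^2$ norm on $\{t<3/4\}$ is at most $C$. They therefore extend holomorphically to the origin, and $t|\nabla v|\le C$ for $t\le1/2$. It follows that, for $s\le1/2$,
$$H_i^{-1}M_i(s)\to M_\infty(s),\qquad \omega_mh\le M_\infty(s)\le\omega_mh+C_1s^2,$$
where $C_1$ does not depend on $\tau$. Since $M_\infty(\tau)\ge\tau$,
$$M_\infty(\tau^2)\ge M_\infty(\tau)-C_1\tau^2\ge(1-C_1\tau)M_\infty(\tau).$$
If $\tau<1/(2+C_1)$, the right side is strictly larger than $\tau M_\infty(\tau)$. This is a contradiction. ∎

**Proposition 2.3.** *Suppose that, for all $0<s\le1$,*
$$M(s)\le\varepsilon_1s^2,\qquad s^{-m}K(B_s)+\kappa\le\eta.$$
*Then $M(s)\le Cs\,(M(1)+\eta)$ for $0<s\le1$.*

*Proof.* Put $M_j=M(\tau^j)$. Suppose that for some $j$
$$M_j>\varepsilon_1^{-1}\tau^{2j}\eta\qquad\text{and}\qquad M_{j+1}\ge\tau M_j.$$
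Lemma 2.2, applied at scale $\tau^j$, shows that both inequalities also hold for $j+1$. By induction $M_{j+k}\ge\tau^kM_j>0$ for all $k$. This is incompatible with $M_{j+k}\le\varepsilon_1\tau^{2(j+k)}$.

Hence, for each $j$, either $M_{j+1}\le\tau M_j$ or
$$M_{j+1}\le\tau^{-m}M_j\le\varepsilon_1^{-1}\tau^{2j-m}\eta.$$
By induction $M_j\le\tau^j(M_0+C\eta)$, and the proposition follows. ∎

## 3. Decay of the height

**Proposition 3.1.** *There is a constant $C_2$ such that for every $\sigma\in(0,1/2)$ there is $\varepsilon>0$ with the following property. Let a configuration on $B_4$ satisfy $\Sigma\cap B_1\ne\emptyset$ and*
$$\int_{B_4}t^2d\mu\le H\le\varepsilon,\qquad\kappa\le\varepsilon H,$$
*with $H>0$. Suppose that there is a Borel set $Z\subset B_2$ with $\mu(B_2\setminus Z)\le\varepsilon$ and*

$$\int_{B_s(x)}|w-w(x)|^2d\mu\le\varepsilon_1s^{m+2}\qquad\text{for }x\in Z,\ 0<s\le1. \tag{3.1}$$

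*Then there is an affine map $\ell:\mathbb R^m\to\mathbb R^2$ with $|\ell(0)|+|\nabla\ell|\le C_2H^{1/2}$ and*
$$\int_{B_\sigma}|w-\ell(z)|^2d\mu\le C_2\sigma^{m+4}H.$$

*Proof.* Consider a sequence satisfying the hypotheses with $\varepsilon_i\to0$. It suffices to prove the conclusion along a subsequence, with $C_2$ independent of $\sigma$ and of the sequence. Let $\theta$, $v$ and $\mathfrak h$ be given by Lemmas 1.4 and 2.1. By (P2), $\theta\ge c>0$. By Lemma 1.3, $\mathfrak h=h\,\mathcal H^m\lfloor L$ in $B_3$ with $0\le h\le C$.

*Step 1. The mean position is harmonic.* The measures $H_i^{-1/2}w\,\mu_i$ have bounded mass, and their mass on $\{t\ge c\}$ tends to zero for each $c>0$. So they subconverge to a measure on $L$. By the Cauchy–Schwarz inequality, in $B_3$ this limit has the form $\theta a\,\mathcal H^m\lfloor L$ with $\theta|a|^2\le h$. In particular $|a|\le C$. Lemma 1.2 shows that $a$ is harmonic for $|z|<2$.

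For any affine map $\ell$, expanding the square gives

$$H_i^{-1}\big|w-H_i^{1/2}\ell(z)\big|^2\mu_i\rightharpoonup t^2|\nabla v|^2dx+\big(h-\theta|a|^2+\theta|a-\ell|^2\big)\mathcal H^m\lfloor L \tag{3.2}$$

in $B_3$.

*Step 2. We have $h=\theta|a|^2$ for a.e. $|z|<2$.* For $J\ge1$, let $Z_i^J$ be the set of $x\in Z_i$ such that
$$|w(x)|^2\le JH_i,\qquad K_i(B_s(x))\le JH_is^m\quad\text{for all }0<s\le1.$$
By Lemma 1.1, $K_i(B_3)\le CH_i$. Chebyshev's inequality, Vitali's covering lemma and the upper bound in (P2) then give
$$\mu_i(B_2\setminus Z_i^J)\le C/J+\varepsilon_i.$$

Let $G^J\subset L$ be the closed set of all cluster points of sequences $x_i\in Z_i^J$. A compact subset of $(L\cap B_2)\setminus G^J$ has a neighborhood that misses $Z^J_i$ for large $i$. Hence
$$\theta\,\mathcal H^m\big((L\cap B_2)\setminus G^J\big)\le C/J.$$

For $x\in Z_i^J$ we have $\int_{B_1(x)}|w-w(x)|^2d\mu_i\le CJH_i$. By (3.1), Proposition 2.3 applies on $B_1(x)$ and gives
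$$\int_{B_s(x)}|w-w(x)|^2d\mu_i\le CJH_is^{m+1}.$$
Let $x_i\in Z_i^J$ converge to $x_0\in G^J$ along a subsequence. We may assume that $H_i^{-1/2}w(x_i)$ converges to a constant. Use (3.2) with $\ell$ equal to this constant. We obtain
$$\int_{L\cap B_{s/2}(x_0)}(h-\theta|a|^2)\,d\mathcal H^m\le CJs^{m+1}.$$
The integrand is nonnegative, so it vanishes almost everywhere on $G^J$. Now let $J\to\infty$.

*Step 3. The function $v$ is smooth across $L$ in $B_2$.* We treat the angular derivative first, and then the radial one.

The function $V=w_1\partial_{w_2}v-w_2\partial_{w_1}v$ is harmonic in $B_4\setminus L$ and belongs to $L^2$. It has mean zero on each circle about $L$. Given $\Phi\in C_c^\infty(B_4)$, let $\Phi^\sharp$ be $\Phi$ minus its average over these circles. Then $\int V\Delta\Phi=\int V\Delta\Phi^\sharp$ and $|\Phi^\sharp|\le Ct$.

Choose $\zeta_k(t)$ equal to $0$ for $t\le e^{-2k}$ and to $1$ for $t\ge e^{-k}$, with $t|\zeta_k'|+t^2|\zeta_k''|\le C/k$. Then
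$$\int V\Delta(\zeta_k\Phi^\sharp)=0,\qquad\|\Delta(\zeta_k\Phi^\sharp)-\zeta_k\Delta\Phi^\sharp\|_{L^2}\le Ck^{-1/2}.$$
So $V$ is harmonic in $B_4$. It vanishes on $L$ because its circular means are zero. Thus

$$|V|\le Ct\quad\text{in }B_3. \tag{3.3}$$

Next we bound the tilt from below. For $\varphi\in C_c^\infty(B_3)$ and $X=\varphi w_pe_j$,
$$T:\nabla X=w_p\partial_j\varphi\,\mu-2w_pQ(e_j,\nabla\varphi)-2\varphi\,Q_{jp}.$$
The integral of the middle term is $O(H_i)$. Hence

$$H_i^{-1/2}\int\varphi\,d(Q_i)_{jp}\to\frac\theta2\int_La_p\,\partial_j\varphi. \tag{3.4}$$

Now fix $0\le\varphi\in C_c^\infty(\{|z|<2\})$. For $0<R\le1/2$ put $\chi_R(t)=\chi(t/R)$. Let $Y_j=(e_j,H_i^{1/2}\partial_ja(z))$, and expand the inequality $\sum_j\int\varphi\chi_RQ_i(Y_j,Y_j)\ge0$. By (3.4) and Lemma 1.4(i),

$$\liminf_{i\to\infty}H_i^{-1}\int\varphi\chi_R\,dK_i\ge\frac\theta2\int_L\varphi|\nabla a|^2. \tag{3.5}$$

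Put $\psi=t^2\chi_R/2$ and $X=\varphi\chi_Rw-\psi\nabla\varphi$. Then

$$T:\nabla X=2\varphi\chi_RK+\varphi\,t\chi_R'\,T(\partial_t,\partial_t)+t^2\chi_R'\,Q(\nabla\varphi,\partial_t)-\psi\,\Delta\varphi\,\mu+2\psi\,Q:\nabla^2\varphi. \tag{3.6}$$

We integrate (3.6), divide by $H_i$, and let $i\to\infty$. Write $o(1)$ for quantities that tend to zero as $R\to0$.

- The last term contributes $O(R^2)$, by Lemma 1.1.
- The third term contributes at most $C\int_{B_3\cap\{R\le t\le2R\}}t|\nabla v||\nabla_zv|$. This is $o(1)$ by Lemma 2.1.
- By (2.2), Step 2 and the harmonicity of $a$, the fourth term contributes
$$-\frac12\int_Lh\,\Delta\varphi+o(1)=-\theta\int_L\varphi|\nabla a|^2+o(1).$$
- By (3.5), the first term contributes at least $\theta\int_L\varphi|\nabla a|^2$.

Only the second term remains, and we conclude that
$$\int\varphi\,t|\chi_R'|\big(2|\partial_tv|^2-|\nabla v|^2\big)\le o(1).$$
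Since $|\nabla v|^2=|\partial_tv|^2+|\nabla_zv|^2+t^{-2}|V|^2$, Lemma 2.1 and (3.3) give

$$I(R):=\int\varphi\,t|\chi_R'|\,|\nabla v|^2\to0\qquad\text{as }R\to0. \tag{3.7}$$

Integrating $I(R)$ over $0<R\le1/2$ shows that $\int_{\{t\le1/2\}}\varphi\,t|\nabla v|^2<\infty$. Since $t^{-1}$ is locally integrable, $\nabla v\in L^1_{\rm loc}(B_2)$. Also, by the Cauchy–Schwarz inequality,
$$\int\varphi|\nabla v||\nabla\chi_R|\le CI(R)^{1/2}\to0.$$
Multiplying test forms by $1-\chi_R$, we see that the $L^1$ form $dv$ is closed and coclosed in all of $B_2$. It is therefore smooth, with harmonic components.

*Step 4. Conclusion.* Since $t^{-1}\in L^{3/2}(B_2)$, Hölder's inequality gives $\int_{B_2}|\nabla v|^{6/7}\le C$. The local maximum estimate for subharmonic functions, which holds for every positive exponent, gives $|\nabla v|\le C$ in $B_1$.

Let $\ell$ be the first order Taylor polynomial of $a$ at $0$. Then $|\ell(0)|+|\nabla\ell|\le C$ and $|a-\ell|\le C|z|^2$ for $|z|\le1$. By (3.2) and Step 2,
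$$\limsup_{i\to\infty}H_i^{-1}\int_{B_\sigma}\big|w-H_i^{1/2}\ell(z)\big|^2d\mu_i\le\int_{B_\sigma}t^2|\nabla v|^2+\theta\int_{L\cap B_\sigma}|a-\ell|^2\le C\sigma^{m+4}.\qquad∎$$

We now iterate this estimate.

**Proposition 3.2.** *For $\beta\in(0,1)$ there are $\varepsilon_3,r_0>0$ with the following property. Let $(z,w)$ be normal coordinates centered at $x\in\Sigma$, let $r_1\le r_0$, and let $Z$ be a Borel set containing $x$. Suppose that*

$$\int_{B_s(y)}|w-w(y)|^2d\mu\le\varepsilon_3s^{m+2},\qquad\mu(B_s\setminus Z)\le\varepsilon_3s^m \tag{3.8}$$

*for all $y\in Z\cap B_{r_1}$ and $0<s\le r_1$. Then there is an $m$-dimensional subspace $T_x$ such that*

$$\int_{B_r}\operatorname{dist}(y,T_x)^2d\mu\le C_*r^{m+2+2\beta}\qquad\text{for }0<r\le r_1, \tag{3.9}$$

*where $C_*=C_*(\beta,r_1)$.*

*Proof.* For $r\le r_1/2$, let
$$E(r)=\min_\ell\ r^{-m-2}\int_{B_r}|w-\ell(z)|^2d\mu,$$
where the minimum is over affine maps, and let $\ell_r$ attain it. Then $E(r)\le\varepsilon_3$. If $\varepsilon_3$ and $r_0$ are small, Lemma 1.4(ii) applies at scale $r$ and gives
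$$r^{-1}|\ell_r(0)|+|\nabla\ell_r|\le C\varepsilon_3^{1/2}.$$

Let $\lambda<1/32$, and let $\varepsilon$ correspond to $\sigma=16\lambda$ in Proposition 3.1. Move the graph of $\ell_r$ to $L$ by a rigid motion, taking the point nearest to $x$ as the new origin. Then dilate by $8/r$. If $\varepsilon_3$ and $r_0$ are small in terms of $\lambda$ and $\varepsilon$, the hypotheses of Proposition 3.1 hold with $H=C(E(r)+r^2/\varepsilon)$. Moreover, the image of $B_{\lambda r}$ lies in $B_\sigma$.

The plane given by that proposition is a graph of slope at most $1$ in the original coordinates. Therefore
$$E(\lambda r)\le C_3\lambda^2\big(E(r)+r^2/\varepsilon\big),$$
with $C_3$ independent of $\lambda$. Fix $\lambda$ so that $C_3\lambda^2\le\frac12\lambda^{2\beta}$. Induction gives $E(r)\le C(\beta,r_1)r^{2\beta}$.

By Lemma 1.4(ii) again,
$$r^{-1}|\ell_r(0)-\ell_{r/2}(0)|+|\nabla\ell_r-\nabla\ell_{r/2}|\le C(\beta,r_1)r^\beta.$$
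Since $\ell_r(0)\to0$, summation over dyadic scales gives a linear map $\ell_0$ with
$$r^{-1}|\ell_r(0)|+|\nabla\ell_r-\nabla\ell_0|\le C(\beta,r_1)r^\beta.$$
Its graph $T_x$ satisfies (3.9). ∎

By Lemma 1.4(i), the estimate (3.9) implies that $\mu_{x,r}\rightharpoonup\Theta(x)\mathcal H^m\lfloor T_x$. So the plane in (3.9) is unique, and the notation agrees with (P4).

*Proof of Theorem B.* By (P4) and the theorems of Lusin and Egorov, almost all of $\Sigma$ is covered by countably many compact sets $Z\subset\Sigma$ with two properties. First, $T_y$ is continuous on $Z$. Second, in normal coordinates at $y$,
$$s^{-m-2}\int_{B_s(y)}\operatorname{dist}(\cdot,T_y)^2d\mu\to0\qquad\text{as }s\to0,$$
uniformly for $y\in Z$.

For $\mathcal H^m$-a.e. $x\in Z$ we have $\mu(B_s(x)\setminus Z)=o(s^m)$ [F, 2.10.19]. At such a point take $L=T_x$. For any $\varepsilon_3$, condition (3.8) holds once $r_1$ is small. Proposition 3.2 now gives (0.2) for every $\beta$.

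If $\operatorname{dist}(y,T_x)\ge c|y|$, then (0.2) gives $\mu(B_{c|y|/2}(y))=O(|y|^{m+2\beta})$. The gradient bound follows from (P3). ∎

## 4. The second fundamental form

Let $\alpha\in(0,1)$ and $\beta=(1+\alpha)/2$. The errors in Lemma 1.2 are quadratic in the height. This will turn the $C^{1,\beta}$ estimate (3.9) into a $C^{2,\alpha}$ estimate.

**Proposition 4.1.** *Let $Z\subset\Sigma$ be a set of points at which (3.9) holds with the same $C_*$ and $r_1$. Then there are $C$ and $r_2>0$ with the following property. For $x\in Z$, choose normal coordinates at $x$ with $T_x=L$. There is a symmetric bilinear map $\mathrm{II}_x:\mathbb R^m\times\mathbb R^m\to\mathbb R^2$ with*
$$\operatorname{tr}\mathrm{II}_x=0,\qquad|\mathrm{II}_x|\le C,$$
*such that every $y=(z_0,w_0)\in Z\cap B_{r_2}$ satisfies*

$$\big|w_0-\tfrac12\mathrm{II}_x(z_0,z_0)\big|\le C|y|^{2+\alpha},\qquad|\Theta(y)-\Theta(x)|\le C|y|^{1+\alpha}. \tag{4.1}$$

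*The angle between $T_y$ and $L$ is at most $C|y|^\beta$.*

*Proof.* Here constants may also depend on $\alpha$, $C_*$ and $r_1$, and all radii are small.

Choose a smooth function $\gamma$ on $[0,\infty)$, constant near $0$ and supported in $[0,1)$, such that $\varphi(z)=\gamma(|z|)$ has integral $1$ over $\mathbb R^m$. Put $\varphi_r=r^{-m}\varphi(\cdot/r)$ and $\psi(z)=\int_{|z|}^\infty\rho\gamma(\rho)d\rho$. Then $\psi$ is smooth and supported in the unit ball, and

$$r\,\partial_r\varphi_r=r^{-m}(\Delta\psi)(\cdot/r). \tag{4.2}$$

*Step 1. Mollified moments.* For $|z|\le r$ define
$$a_r(z)=\int\varphi_r(z'-z)\,\chi(|w'|/r)\,w'\,d\mu(z',w'),\qquad b_r(z)=\int\varphi_r(z'-z)\,\chi(|w'|/r)\,d\mu(z',w').$$

At scale $r$ we have $\int_{B_4}t^2d\mu_{x,r}+\kappa\le Cr^{2\beta}$. Apply Lemma 1.2 to translates of $\varphi$, $\psi$ and their derivatives, and use (4.2). When $\partial_r$ falls on $\chi$, the resulting term is supported in $\{t\ge r\}$ and is bounded directly by (3.9). We obtain, for $|z|\le r$ and $0\le k\le3$,

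$$|r\nabla b_r|+|r\partial_rb_r|\le Cr^{2\beta},\qquad|\Delta a_r|\le Cr^{\alpha},\qquad|r\partial_r\nabla^ka_r|\le Cr^{2+\alpha-k}. \tag{4.3}$$

Since $b_r(0)\to\Theta(x)$ as $r\to0$, it follows that

$$b_r(z)=\Theta(x)+O(r^{2\beta})\qquad\text{for }|z|\le r. \tag{4.4}$$

We draw three consequences from the last estimate in (4.3).

- By (3.9) and the Cauchy–Schwarz inequality, $a_r(0)$ and $\nabla a_r(0)$ tend to zero as $r\to0$. So they are $O(r^{2+\alpha})$ and $O(r^{1+\alpha})$, respectively.
- The Hessian $\nabla^2a_r(0)$ converges as $r\to0$, with error $O(r^\alpha)$. We call the limit $\Theta(x)\mathrm{II}_x$. It is bounded, and it is trace free because $\Delta a_r(0)\to0$.
- Integrating from $r$ up to a fixed radius gives $|\nabla^3a_r(z)|\le Cr^{\alpha-1}$ for $|z|\le r$.

Taylor's formula now gives

$$a_r(z)=\tfrac12\Theta(x)\,\mathrm{II}_x(z,z)+O(r^{2+\alpha})\qquad\text{for }|z|\le r. \tag{4.5}$$

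*Step 2. Comparison with the points of $Z$.* Let $y=(z_0,w_0)\in Z$ and $r=|y|>0$. Let $P$ be the affine plane through $y$ in the direction $T_y$. In $B_s(y)$, the surface $\exp_y(T_y)$ is within $Cs^2$ of $P$. So (3.9) at $y$ gives
$$\int_{B_s(y)}\operatorname{dist}(\cdot,P)^2d\mu\le Cs^{m+2+2\beta}.$$
Apply Lemma 1.4(ii), at scale $r$, to the components of the displacement from $P$, restricted to $L$. We find that $L\cap B_r$ is within $Cr^{1+\beta}$ of $P$. Hence the angle between $P$ and $L$ is at most $Cr^\beta$, and $|w_0|\le Cr^{1+\beta}$. Consequently

$$\int_{B_{4s}(y)}|w-w_0|^2d\mu\le Cs^{m+2}r^{2\beta}\qquad\text{for }0<s\le r. \tag{4.6}$$

Define
$$A(s)=\int\varphi_s(z-z_0)\,\chi(|w-w_0|/s)\,(w-w_0)\,d\mu .$$
Then $A(s)=O(s)$ by (P2). Use (4.2), (4.6), and Lemma 1.2 centered at $y$ with $\kappa\le Cr^2$. They give $|A'(s)|\le Cr^{2\beta}$ for $s\le r$. Hence $|A(r)|\le Cr^{2+\alpha}$.

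The cutoffs $\chi(|w-w_0|/r)$ and $\chi(|w|/r)$ differ only where $t\ge r/2$. The part of that region in $B_{4r}$ has mass $O(r^{m+2\beta})$. Therefore
$$a_r(z_0)-w_0\,b_r(z_0)=O(r^{2+\alpha}).$$
Since $\Theta(x)$ is bounded below, (4.4) and (4.5) yield the first estimate in (4.1).

*Step 3. The density.* Put
$$D=r^{-m}\int\gamma\big(\operatorname{dist}_M(y,\cdot)/r\big)\,d\mu .$$
For $\xi=(z,w)$ we have $|\gamma(|\xi|)-\varphi(z)\chi(t)|\le Ct^2$, and both functions are supported in $B_3$. Passing between normal coordinates at $x$ and at $y$ changes lengths and masses by factors $1+O(r^2)$.

In the coordinates at $x$, (4.6) and the comparison of cutoffs above give $D=b_r(z_0)+O(r^{2\beta})$. By (4.4), $D=\Theta(x)+O(r^{2\beta})$. In the coordinates at $y$, the same argument gives $D=\Theta(y)+O(r^{2\beta})$. As $2\beta=1+\alpha$, this proves the second estimate in (4.1). ∎

*Proof of Theorem A.* For a positive integer $k$, consider the set of $x\in\Sigma$ at which (3.9) holds with $C_*=k$ and $r_1=1/k$. These sets are closed, and by Theorem B they cover almost all of $\Sigma$. Let $Z$ be a small compact piece of one of them. Statement (ii) holds on $Z$ by Proposition 4.1.

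For $x\in Z$, let $S_x$ be the graph of $\frac12\mathrm{II}_x(z,z)$ in normal coordinates at $x$. The Christoffel symbols vanish at the origin, so the mean curvature of $S_x$ at $x$ is $\operatorname{tr}\mathrm{II}_x=0$.

By Proposition 4.1, in a single chart $Z$ is the graph of a Lipschitz map $f:E\to\mathbb R^2$, where $E\subset\mathbb R^m$ is compact. In this chart each $S_x$ is, near $x=(z,f(z))$, the graph of a function with uniform $C^3$ bounds. Let $P_z$ be the second order Taylor polynomial of that function at $z$. By (4.1),

$$|f(z')-P_z(z')|\le C|z'-z|^{2+\alpha}\qquad\text{for }z,z'\in E. \tag{4.7}$$

By Lebesgue's density theorem, almost all of $E$ is covered by countably many compact sets $E'\subset E$ such that
$$|E\cap B_r(z)|\ge\tfrac12|B_r(z)|\qquad\text{for }z\in E',\ 0<r\le\operatorname{diam}E'.$$
Let $z,z'\in E'$ and $r=|z-z'|$. By (4.7), $|P_z-P_{z'}|\le Cr^{2+\alpha}$ on at least half of $B_r(z)$. Since $P_z-P_{z'}$ is a quadratic polynomial, it follows that
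$$|\nabla^k(P_z-P_{z'})(z)|\le Cr^{2+\alpha-k},\qquad k=0,1,2.$$

These are the hypotheses of Whitney's extension theorem [St, Ch. VI, Theorem 4]. It provides $\tilde f\in C^{2,\alpha}(\mathbb R^m,\mathbb R^2)$ whose second order Taylor polynomial at each $z\in E'$ is $P_z$. The graph of $\tilde f$ contains the part of $Z$ over $E'$. At each point $x$ of that part it agrees with $S_x$ to second order, so its mean curvature vanishes there. Taking these graphs as the $S_j$ proves the theorem. ∎

*Proof of the Corollary.* At almost every point of $S\cap Z_j$, this set has density one in both $S$ and $S_j$. At such a point the two submanifolds have the same tangent plane and the same second fundamental form. ∎

*Proof of Theorem C.* Put $\theta=\Theta(x_0)$ and let $\delta>0$. By the monotonicity in (P2),
$$\mu(B_s(y))\le(\theta+\delta)\omega_ms^m$$
for all $y$ near $x_0$ and all small $s$. By the hypotheses and (0.1),
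$$\nu(B_s(y))\ge(\theta-\delta)\omega_ms^m$$
for $y\in\Sigma$ near $x_0$ and all small $s$. Hence $\mu(B_s(y)\setminus\Sigma)\le2\delta\omega_ms^m$ for such $y$ and $s$.

Since $\Sigma$ is $C^1$, it follows for small $\delta$ that (3.8) holds at every $x\in\Sigma$ near $x_0$, with $Z=\Sigma$, $L=T_x\Sigma$ and a common $r_1$. Thus (3.9) holds uniformly near $x_0$, with $T_x=T_x\Sigma$.

By (4.1), $\Theta$ has zero derivative along $\Sigma$, and so it is constant near $x_0$. In the proof of Theorem A we may now take $E$ and $E'$ to be balls. So $\Sigma$ is of class $C^{2,\alpha}$ near $x_0$, with zero mean curvature. It is smooth by Schauder theory.

Finally, let $y\notin\Sigma$ be near $x_0$, at distance $\rho$ from $\Sigma$. Apply (3.9) at a nearest point of $\Sigma$. This gives $\mu(B_{\rho/2}(y))\le C\rho^{m+2\beta}$, and (P3) gives $|\nabla u(y)|\le C\rho^{\beta-1}$. Hence
$$\int_{B_s}|\nabla u|^2\le Cs^{n-2+2\beta}$$
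for all small balls near $x_0$. By Morrey's lemma, $u$ is continuous there. It is weakly harmonic, because it is harmonic off $\Sigma$ and $\Sigma$ has zero $2$-capacity. Continuous weakly harmonic maps are smooth [S]. ∎

## 5. Yang–Mills connections

We point out the changes needed to prove Theorem D. Now $m=n-4$ and $w\in\mathbb R^4$. Normalize $|F|^2=\sum_{i<j}|F_{ij}|^2$. Let $Q$ be a weak limit of the tensors
$$(X,Y)\mapsto\langle\iota_XF_{A_k},\iota_YF_{A_k}\rangle\,dv.$$
Then $Q\ge0$, $\operatorname{tr}Q=2\mu$, and $T=\mu g-2Q$ is divergence free.

By [T, Chapters 2 and 3], properties (P2) and (P4) hold. So does (P3), with a smooth Yang–Mills connection $A$ in place of $u$ and the estimate
$$r^2|F_A|+r^3|\nabla_AF_A|\le C\big(r^{-m}\mu(B_r(x))\big)^{1/2}.$$
In a configuration we put $\mu=\frac12\sum_iQ_{ii}$. The relations (1.2) are unchanged, since
$$\operatorname{tr}T=(n-4)\mu,\qquad\sum_pT_{pp}=4\mu-2(2\mu-K)=2K.$$
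Thus Section 1 applies as it stands.

Lemma 2.1 is replaced by the following.

**Lemma 5.1.** *Assume (2.1). Along a subsequence,*
$$H_i^{-1}t^2\mu_i\rightharpoonup t^2|\Phi|^2dx+\mathfrak h.$$
*Here $\mathfrak h$ is a measure on $L$, and $\Phi$ is a smooth, closed and coclosed Lie algebra valued $2$-form on all of $B_R$. It satisfies $|\Phi|\le C$ in $B_{R/2}$.*

*Proof.* Cover $B_R\setminus L$ by a locally finite family of small balls. On each of them, (P3) and Uhlenbeck's theorem [U] give, for large $i$, a Coulomb gauge in which $\|A_i\|_{C^2}=O(H_i^{1/2})$. The transition functions then have derivatives of order $H_i^{1/2}$, and so they subconverge to constants.

The forms $H_i^{-1/2}F_{A_i}$ therefore subconverge to a closed and coclosed form $\Phi$ with values in a flat bundle over $B_R\setminus L$. This bundle is trivial, because $B_R\setminus L$ is simply connected.

We have $\int t^2|\Phi|^2\le1$. Since $t^{-1}$ is locally square integrable in codimension four, $\|\Phi\|_{L^1}\le C$. Moreover,
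$$\int|\Phi||\nabla\chi_\rho|\le C\Big(\int_{\{\rho\le t\le2\rho\}}t^2|\Phi|^2\Big)^{1/2}\to0\qquad\text{as }\rho\to0.$$
So $\Phi$ is closed and coclosed across $L$. Its components are harmonic, which gives the bound. ∎

*Proof of Theorem D.* The proof of Lemma 2.2 used $v$ only through two facts: its energy density is independent of $z$, and it contributes at most $C_1s^2$ to $M_\infty(s)$. For $\Phi$, the first follows from the translation invariance of the limit measure, which is proved as before. The second follows from Lemma 5.1. So Lemma 2.2 and Proposition 2.3 hold.

In Proposition 3.1, Steps 1 and 2 are unchanged, and Lemma 5.1 replaces Step 3 and the gradient bound in Step 4. The proofs of Proposition 3.2, (0.2), Proposition 4.1, Theorem A and the Corollary use only Proposition 3.1, Section 1, (P2) and (P4). They therefore carry over. ∎
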